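# Optimal Nonlinear Shrinkage from Missing, Censored and Discrete Data: Covariance Matrix Estimation, PCA and Matrix Completion in Large Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlinear shrinkage is the standard way to estimate a large unstructured covariance matrix, but its theory requires a fully observed data matrix. We determine the optimal estimator when each entry of a Gaussian sample is seen only through a log-concave likelihood and the population eigenvectors are uniformly distributed. This covers missing, censored, binary, ordinal and count data. For every limiting population spectrum, the asymptotic Bayes risk equals the risk of nonlinear shrinkage on complete data contaminated by white noise. The variance of that noise is the unique root of a scalar equation. A polynomial-time iteration attains this risk, and it does not need to know the spectrum. The same iteration gives optimal principal components. It also completes random matrices of proportional rank, to any relative accuracy, as soon as the observed entries outnumber the free parameters by a fixed factor greater than one.

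KEY WORDS: Large-dimensional asymptotics, matrix completion, missing data, nonlinear shrinkage, principal component analysis.

## 1 Introduction

This paper considers three problems for data whose dimension $p$ is comparable to the sample size $n$: estimating the covariance matrix, choosing principal components, and reconstructing the data matrix itself. For complete data, the first two are handled by *nonlinear shrinkage*. Ledoit and Péché (2011) found the best correction to the sample eigenvalues, and Ledoit and Wolf (2015) made it feasible, for both $p<n$ and $p>n$, by estimating the population spectrum.

Large data sets are seldom complete. Entries are missing, fall below a detection limit, or are recorded as ratings or counts. Such mechanisms act coordinate by coordinate, so they destroy the rotation equivariance on which nonlinear shrinkage rests. There is no longer a sufficient sample covariance matrix, nor an evident choice of eigenvectors to retain.

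Existing results address parts of this difficulty. Lounici (2014) and Cai and Zhang (2016) obtain rates of convergence with missing data, but rates do not discriminate between estimators when none is consistent. Jurczak and Rohde (2017) compute the limiting spectrum of a particular estimator. Sharp asymptotic results are available when the signal has fixed rank; see Lesieur et al. (2015), Liu et al. (2018) and Dobriban et al. (2020). For a general spectrum, neither the smallest attainable risk nor an estimator attaining it appears to have been established, even for entries missing completely at random.

Our first contribution is to compute that risk, averaged over the population eigenvectors. The whole effect of the observation mechanism is captured by one number, an *equivalent noise level* $t_*$. The lower bound applies to all estimators.

Our second contribution is an estimator that attains the bound. It alternates between an entrywise scoring step and a nonlinear shrinkage step. This produces pseudo-data that behave like the complete sample plus white noise of variance $t_*$. Hence there is no gap between statistical and computational limits in this problem.

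Our third contribution concerns the other two problems. The same pseudo-data give the optimal principal components and the optimal reconstruction of the data matrix. In particular, they solve approximate matrix completion at proportional rank down to the parameter-counting threshold.

Section 2 defines the equivalent noise level. Section 3 treats covariance matrix estimation, and Section 4 treats PCA and matrix completion. Section 5 concludes. All proofs are in the appendix.

## 2 The Equivalent Noise Level

### 2.1 Asymptotic Framework

Throughout, $p/n\to c\in(0,1)\cup(1,\infty)$, $N:=np$, and $\|\cdot\|_F$ is the unnormalized Frobenius norm.

**(A1)** The population covariance matrix is $\Sigma=O\,\mathrm{Diag}(\tau_1,\dots,\tau_p)\,O^\top$, where $O$ is uniformly distributed on the orthogonal group. The eigenvalues are nonrandom and lie in a fixed interval $[\tau_-,\tau_+]\subset(0,\infty)$. Their empirical distribution converges weakly to a law $H$, whose mean is denoted by $\rho$.

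**(A2)** Given $\Sigma$, the rows of the $n\times p$ matrix $X$ are i.i.d. $N(0,\Sigma)$. One observes only $Y_{ij}=\phi(X_{ij},\varepsilon_{ij})$. Here $\phi$ is a known measurable map between Euclidean spaces, and the $\varepsilon_{ij}$ are i.i.d., of known law, and independent of $(\Sigma,X)$.

Let $P(dy\mid x)$ be the law of $y=\phi(x,\varepsilon)$, and let $\nu$ be the law of $y$ when $x\sim N(0,1)$. The *likelihood* of $y$ is the measure $\ell_y$ defined by $P(dy\mid x)\,dx=\ell_y(dx)\,\nu(dy)$.

**(A3)** Each $\ell_y$ either has a log-concave density or is concentrated at one point.

An exactly observed entry gives a point mass, and an entry missing completely at random gives a constant density. A censored, rounded, binary or ordinal entry gives the indicator of an interval. Logistic responses, Poisson counts with log link and additive log-concave noise also satisfy (A3), as do combinations of these mechanisms with missingness.

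For $0<v\le\rho$, the *scalar model* is
$$\mu\sim N(0,\rho-v),\qquad x\mid\mu\sim N(\mu,v),\qquad y=\phi(x,\varepsilon).$$
One should think of $\mu$ as a forecast of an entry from all the other entries. Define
$$L_v(y\mid\mu):=\int\frac{e^{-(x-\mu)^2/2v}}{\sqrt{2\pi v}}\,\ell_y(dx),\qquad g_v(y,\mu):=\partial_\mu\log L_v(y\mid\mu)=\frac{\mathbb E(x\mid\mu,y)-\mu}{v}.$$
Thus $L_v(\cdot\mid\mu)$ is the conditional $\nu$-density of $y$, and $j(v):=\mathbb E\,g_v(y,\mu)^2$ is the Fisher information of one observation. The last assumption excludes observations that are useless or perfect.

**(A4)** $0<vj(v)<1$ for all $v\in(0,\rho]$.

### 2.2 The White-Noise Benchmark

For $t\ge0$, let $X_t:=X+\sqrt t\,Z$, where $Z$ is an independent standard Gaussian matrix, and let $S:=X_t^\top X_t/n$. We use the following known facts.

The spectral distribution of $S$ converges almost surely to a law $F_t$ (Silverstein, 1995). Apart from an atom of mass $(1-1/c)_+$ at zero, $F_t$ has a continuous density with compact support in $(0,\infty)$. Its Stieltjes transform has a continuous boundary value $\breve m_t$ on $\mathbb R\setminus\{0\}$ (Silverstein and Choi, 1995). For $\lambda>0$, set
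$$\delta_t(\lambda):=\frac{\lambda}{|1-c-c\lambda\breve m_t(\lambda)|^2},\qquad \psi_t(\lambda):=\frac{1-c}{\lambda}-2c\,\mathrm{Re}\,\breve m_t(\lambda).\tag{2.1}$$
When $c>1$, set $\delta_t(0):=1/[(c-1)\,c\int_{\lambda>0}\lambda^{-1}dF_t]$.

Ledoit and Péché (2011, Theorems 1.4 and 1.5 of the arXiv version) show that, almost surely, for bounded continuous $f$,
$$\frac1p\mathrm{Tr}[(\Sigma+tI)f(S)]\to\int f\delta_t\,dF_t,\qquad \frac1p\mathrm{Tr}[(\Sigma+tI)^{-1}f(S)]\to\int f\psi_t\,dF_t.\tag{2.2}$$
We need the second limit only when $f(0)=0$. Off the support of $F_t$, we redefine $\delta_t$ and $\psi_t$ so that both are bounded and continuous on $[0,\infty)$, with $\tau_-+t\le\delta_t\le\tau_++t$.

The limiting Fisher information per entry of $X_t$ turns out to be
$$J(t):=\int\lambda\,\psi_t(\lambda)^2\,dF_t(\lambda).$$

### 2.3 A Scalar Equation

The function $J$ describes the population, and the function $j$ describes the observation mechanism. The equivalent noise level balances the two.

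**Theorem 2.1.** *Under (A1)–(A4), the equations*
$$J(t)=j(v)=\frac1{t+v}\tag{2.3}$$
*have a unique solution $(t_*,v_*)$ in $(0,\infty)\times(0,\rho]$. The sequences*
$$v_0:=\rho,\qquad t_k:=\frac1{j(v_k)}-v_k,\qquad v_{k+1}:=\frac1{J(t_k)}-t_k\tag{2.4}$$
*decrease to $v_*$ and $t_*$.*

Uniqueness is what rules out a computationally hard regime. It rests on the fact that $tJ(t)$ is increasing for every spectrum $H$ (Lemma A.2).

**Remark 2.1 (Missing data).** If each entry is observed independently with probability $\alpha\in(0,1)$, then $j(v)=\alpha/v$. Equation (2.3) becomes
$$t_*J(t_*)=1-\alpha.\tag{2.5}$$

## 3 Covariance Matrix Estimation

### 3.1 Oracle Shrinkage

Suppose first that $H$ is known. Start from $M_0:=0$ and iterate
$$R_k:=M_k+\frac{g_{v_k}(Y,M_k)}{j(v_k)},\qquad S_k:=\frac{R_k^\top R_k}{n},\qquad M_{k+1}:=R_k-\frac{R_k\,\psi_{t_k}(S_k)}{J(t_k)}.\tag{3.1}$$
Here $g_{v_k}$ acts on entries and $\psi_{t_k}$ acts on eigenvalues. Each round costs one spectral decomposition. For missing data with observation mask $\Omega$, the first step is simply $R_k=M_k+\alpha^{-1}\Omega\circ(X-M_k)$.

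The estimators of $\Sigma$ and $X$ are
$$\widehat\Sigma_k:=\delta_{t_k}(S_k)-t_kI,\qquad \widehat X_k:=R_k-t_kR_k\psi_{t_k}(S_k).$$

Although the same observations are reused in every round, the pseudo-data $R_k$ behave like the white-noise sample $X_{t_k}$.

**Theorem 3.1.** *Assume (A1)–(A4), fix $k$, and let $n\to\infty$.*

*(i) At a uniformly chosen entry $e$, the triple $(M_{k,e},X_e,\varepsilon_e)$ converges in law to $(\mu,x,\varepsilon)$ of the scalar model with $v=v_k$.*

*(ii) The spectral distribution of $S_k$ converges in probability to $F_{t_k}$, together with its mean. For bounded continuous $f$,*
$$\frac1p\mathbb E\,\mathrm{Tr}[(\Sigma+t_kI)f(S_k)]\to\int f\delta_{t_k}\,dF_{t_k}.$$

*(iii) $N^{-1}\mathbb E\|R_k-X\|_F^2\to t_k$ and $N^{-1}\mathbb E\|\widehat X_k-X\|_F^2\to t_k-t_k^2J(t_k)$.*

### 3.2 Optimality Among All Estimators

The following is our main result. The infima range over all measurable functions of $Y$, which may use the population eigenvalues and unlimited computation.

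**Theorem 3.2.** *Under (A1)–(A4),*
$$\inf_{\widehat\Sigma}\frac1p\mathbb E\|\widehat\Sigma-\Sigma\|_F^2\to\int(\tau+t_*)^2dH(\tau)-\int\delta_{t_*}^2\,dF_{t_*},\tag{3.2}$$
$$\inf_{\widehat X}\frac1N\mathbb E\|\widehat X-X\|_F^2\to\frac{t_*v_*}{t_*+v_*}.\tag{3.3}$$
*The iteration (3.1) attains both limits. In fact, it computes the posterior means:*
$$\lim_{k\to\infty}\limsup_{n\to\infty}\left\{\frac1p\mathbb E\|\widehat\Sigma_k-\mathbb E(\Sigma\mid Y)\|_F^2+\frac1N\mathbb E\|\widehat X_k-\mathbb E(X\mid Y)\|_F^2\right\}=0.\tag{3.4}$$

The limit in (3.2) is exactly the loss of oracle nonlinear shrinkage on a complete sample with covariance matrix $\Sigma+t_*I$. Being a Bayes risk, it also bounds from below the minimax risk over all covariance matrices with the given eigenvalues.

**Remark 3.1.** With missing data, $R_0$ is the familiar zero-filled and rescaled data matrix. Its noise level is $\rho(1-\alpha)/\alpha$. Iterating lowers this to $v_*(1-\alpha)/\alpha$, so the variance of an entry is replaced by the variance of its forecast error. Theorem 4.1 shows that the ratio of the two can be arbitrarily large.

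### 3.3 Spectrum Estimation and a Bona Fide Estimator

Now suppose that only $\tau_-$, $\tau_+$ and $\rho$ are known. Some normalization such as $\rho$ is unavoidable, since signs, for example, carry no information about scale.

The matrix $R_0$ and the number $t_0$ can be computed without further knowledge of $H$. Let $q^i_{n,p}(\mathbf s)$ be the QuEST function of Ledoit and Wolf (2015). It is the average, over $[(i-1)/p,i/p]$, of the quantile function of the limiting sample spectrum generated by population eigenvalues $\mathbf s$ and concentration $p/n$. With all eigenvalues in increasing order, define
$$\widehat{\boldsymbol\tau}\in\operatorname*{argmin}_{\mathbf s\in[\tau_-,\tau_+]^p}\ \frac1p\sum_{i=1}^p\left[q^i_{n,p}(\mathbf s+t_0\mathbf 1)-\lambda_i(S_0)\right]^2.$$

Run (2.4) and (3.1) with $H$ replaced by the empirical distribution of $\widehat{\boldsymbol\tau}$, and $c$ replaced by $p/n$. Evaluate the formulas (2.1) directly at the eigenvalues of $S_k$. Truncate $\delta_t$ to $[\tau_-+t,\tau_++t]$, $\psi_t$ to $[0,1/\tau_-]$, and $v_k$ to $[\tau_-,\rho]$. Call the resulting estimator $\widetilde\Sigma_k$.

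**Theorem 3.3.** *Under (A1)–(A4), $p^{-1}\sum_i(\widehat\tau_i-\tau_i)^2\to0$ in probability. For every $k$, $p^{-1}\mathbb E\|\widetilde\Sigma_k-\widehat\Sigma_k\|_F^2\to0$. Hence $\widetilde\Sigma_k$ also attains (3.2) as $k\to\infty$.*

### 3.4 Comparison with Other Approaches

The iteration (3.1) belongs to the family of expectation-consistent and orthogonal message-passing algorithms (Opper and Winther, 2005; Ma and Ping, 2017; Rangan et al., 2019). Xue et al. (2019) apply an algorithm of this family to low-rank recovery. The standard analysis requires a measurement operator that is orthogonally invariant on $\mathbb R^N$, which entrywise observation is not.

The recent preprint of He et al. (2026) studies extensive-rank denoising under i.i.d. non-Gaussian noise, a problem that overlaps with ours. We have not been able to make a detailed comparison with it, and we claim no priority for the form of (2.3) or (3.1).

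Maillard et al. (2024) combine message passing with spectral shrinkage, and Xu et al. (2025) prove exact limits for sensing a matrix of proportional rank. Both concern dense random measurements. For white noise, optimal shrinkage of singular values is studied by Troiani et al. (2022) and Pourkamali and Macris (2024). Versions of Lemma A.1(i) and formula (A.2) appear in that literature.

Our proofs borrow two devices. The first is expansion in graph matrices (Ahn et al., 2016; Jones and Pesenti, 2024), with the counting of first and last appearances used by Hsieh et al. (2023). It is known that a single entrywise nonlinearity can act like white noise (Cheng and Singer, 2013; Speicher and Wendel, 2024). Theorem 3.1 shows that this survives any fixed number of alternations with spectral maps.

The second device is the area argument (Montanari and Tse, 2006; Deshpande and Montanari, 2014). It proves an algorithm optimal by showing that its errors integrate to a known entropy. To reach $\Sigma$, we apply it to a sample augmented by rows observed at exactly the equivalent noise level.

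## 4 Principal Component Analysis and Matrix Completion

### 4.1 Principal Components

An orthogonal projection $\Pi$ captures the out-of-sample variation $\mathrm{Tr}(\Pi\Sigma)$. If $\Pi$ is a function of $Y$, then $\mathbb E\,\mathrm{Tr}(\Pi\Sigma)=\mathbb E\,\mathrm{Tr}[\Pi\,\mathbb E(\Sigma\mid Y)]$. So (3.4) and the Cauchy–Schwarz inequality give the following.

**Corollary 4.1.** *Under (A1)–(A4), with the supremum taken over all data-dependent orthogonal projections,*
$$\lim_{k\to\infty}\limsup_{n\to\infty}\ \sup_\Pi\ \frac1p\left|\mathbb E\,\mathrm{Tr}(\Pi\Sigma)-\mathbb E\,\mathrm{Tr}(\Pi\widehat\Sigma_k)\right|=0.$$

Thus the leading eigenvectors of $\widehat\Sigma_k$ are asymptotically the best principal components that can be extracted from $Y$. The corresponding eigenvalues measure the variation they explain.

### 4.2 Completion at the Parameter-Counting Threshold

Let $L$ have i.i.d. $N(0,\Sigma_0)$ rows. Suppose that $\Sigma_0$ is as in (A1), except that it is positive semidefinite of rank $r$, with $r/p\to\gamma\in(0,\min\{1,1/c\})$. Matrices of rank $r$ have $r(n+p-r)$ free parameters. As a fraction of $N$, this number tends to
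$$\alpha_*:=1-(1-\gamma)(1-c\gamma).$$

**Theorem 4.1.** *Let each entry of $L$ be observed independently with probability $\alpha\in(\alpha_*,1)$, in Gaussian noise of variance $\sigma^2>0$. Run (3.1) for missing data with $\Sigma=\Sigma_0+\sigma^2I$. Then*
$$\limsup_{k\to\infty}\limsup_{n\to\infty}\frac1N\mathbb E\|R_k-L\|_F^2\le2\sigma^2\,\frac{1-\alpha_*}{\alpha-\alpha_*}.$$

If the observations are noiseless, one may add noise of arbitrarily small variance. So any prescribed relative accuracy is reached, for every $\alpha>\alpha_*$, with a number of spectral decompositions that does not grow with $n$. By comparison, the guarantees of Candès and Recht (2009) and Keshavan et al. (2010) cover other ranks and nonrandom matrices, but require oversampling by an unspecified or growing factor.

## 5 Conclusion

For a large unstructured covariance matrix, log-concave degradation of the entries costs exactly as much as a computable amount of white noise. Alternating entrywise scoring with nonlinear shrinkage converts the first kind of degradation into the second, with no loss of asymptotic efficiency. Spectrum estimation, covariance matrix estimation, PCA and imputation then proceed as they would with complete data.

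The results concern Gaussian latent data, average over the population eigenvectors, and come without rates. Without log-concavity, our proof of uniqueness in (2.3) does not apply, and we make no optimality claim.

## References

Ahn, K., Medarametla, D., and Potechin, A. (2016). Graph matrices: norm bounds and applications. arXiv:1604.03423.

Cai, T. T. and Zhang, A. (2016). Minimax rate-optimal estimation of high-dimensional covariance matrices with incomplete data. *Journal of Multivariate Analysis*, 150.

Candès, E. J. and Recht, B. (2009). Exact matrix completion via convex optimization. *Foundations of Computational Mathematics*, 9.

Cheng, X. and Singer, A. (2013). The spectrum of random inner-product kernel matrices. *Random Matrices: Theory and Applications*, 2.

Deshpande, Y. and Montanari, A. (2014). Information-theoretically optimal sparse PCA. *IEEE International Symposium on Information Theory*.

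Dobriban, E., Leeb, W., and Singer, A. (2020). Optimal prediction in the linearly transformed spiked model. *Annals of Statistics*, 48.

Guo, D., Shamai, S., and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Transactions on Information Theory*, 51.

Guo, D., Wu, Y., Shamai, S., and Verdú, S. (2011). Estimation in Gaussian noise: properties of the minimum mean-square error. *IEEE Transactions on Information Theory*, 57.

He, Z., Chen, Q., Ma, J., Zhang, H., and Yuan, X. (2026). Extensive-rank matrix denoising under i.i.d. non-Gaussian noise. arXiv:2611.29179.

Hsieh, J.-T., Kothari, P. K., Potechin, A., and Xu, J. (2023). Ellipsoid fitting up to a constant. *ICALP*.

Jones, C. and Pesenti, L. (2024). Fourier analysis of iterative algorithms. arXiv preprint.

Jurczak, K. and Rohde, A. (2017). Spectral analysis of high-dimensional sample covariance matrices with missing observations. *Bernoulli*, 23.

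Keshavan, R. H., Montanari, A., and Oh, S. (2010). Matrix completion from a few entries. *IEEE Transactions on Information Theory*, 56.

Ledoit, O. and Péché, S. (2011). Eigenvectors of some large sample covariance matrix ensembles. *Probability Theory and Related Fields*, 151. arXiv:0911.3010.

Ledoit, O. and Wolf, M. (2015). Spectrum estimation: a unified framework for covariance matrix estimation and PCA in large dimensions. *Journal of Multivariate Analysis*, 139. arXiv:1406.6085.

Lesieur, T., Krzakala, F., and Zdeborová, L. (2015). MMSE of probabilistic low-rank matrix estimation: universality with respect to the output channel. *Allerton Conference*.

Liu, L. T., Dobriban, E., and Singer, A. (2018). ePCA: high dimensional exponential family PCA. *Annals of Applied Statistics*, 12.

Lounici, K. (2014). High-dimensional covariance matrix estimation with missing observations. *Bernoulli*, 20.

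Ma, J. and Ping, L. (2017). Orthogonal AMP. *IEEE Access*, 5.

Maillard, A., Troiani, E., Martin, S., Krzakala, F., and Zdeborová, L. (2024). Bayes-optimal learning of an extensive-width neural network from quadratically many samples. *NeurIPS*.

Montanari, A. and Tse, D. (2006). Analysis of belief propagation for non-linear problems: the example of CDMA. *IEEE Information Theory Workshop*.

Opper, M. and Winther, O. (2005). Expectation consistent approximate inference. *Journal of Machine Learning Research*, 6.

Pourkamali, F. and Macris, N. (2024). Rectangular rotational invariant estimator for high-rank matrix estimation. arXiv preprint.

Rangan, S., Schniter, P., and Fletcher, A. K. (2019). Vector approximate message passing. *IEEE Transactions on Information Theory*, 65.

Silverstein, J. W. (1995). Strong convergence of the empirical distribution of eigenvalues of large dimensional random matrices. *Journal of Multivariate Analysis*, 55.

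Silverstein, J. W. and Choi, S. I. (1995). Analysis of the limiting spectral distribution of large dimensional random matrices. *Journal of Multivariate Analysis*, 54.

Speicher, R. and Wendel, A. (2024). Entrywise application of non-linear functions on orthogonally invariant matrices. arXiv preprint.

Szarek, S. J. (1982). Nets of Grassmann manifold and orthogonal group. *Proceedings of Research Workshop on Banach Space Theory*, University of Iowa.

Troiani, E., Erba, V., Krzakala, F., Maillard, A., and Zdeborová, L. (2022). Optimal denoising of rotationally invariant rectangular matrices. *Mathematical and Scientific Machine Learning*.

Xu, Y., Maillard, A., Zdeborová, L., and Krzakala, F. (2025). Fundamental limits of matrix sensing: exact asymptotics, universality, and applications. *COLT*.

Xue, Z., Yuan, X., Ma, J., and Ma, Y. (2019). TARM: a turbo-type algorithm for affine rank minimization. *IEEE Transactions on Signal Processing*, 67.

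## Appendix A: Mathematical Proofs

We write $\mathrm{Ent}$ for entropy. It is taken relative to $\nu$ for the entries of $Y$, and relative to Lebesgue measure otherwise. For positive definite matrices, put
$$D(A,B):=\mathrm{Tr}(A^{-1}B)-\log\det(A^{-1}B)-p.$$
If both spectra lie in a fixed compact subset of $(0,\infty)$, then $\|A-B\|_F^2\le C\,D(A,B)$.

We use two identities for a Gaussian observation $\sqrt s\,x+z$, also conditionally on other data. The derivative in $s$ of the mutual information is half the minimum mean squared error (the I-MMSE identity; Guo et al., 2005). For scalar $x$, the derivative of that error is minus the expected square of the posterior variance (Guo et al., 2011).

### A.1 The White-Noise Model

**Lemma A.1.** *Let $t\ge0$, and let $p_t$ be the density of $X_t$.*

*(i) $N^{-1}\mathbb E\|\nabla\log p_t(X_t)+X_t\psi_t(S)\|_F^2\to0$. Moreover, $N^{-1}\mathrm{Ent}(X_t)$ has a limit $h(t)=h(0)+\frac12\int_0^tJ$, and*
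$$\tfrac12\log2\pi e(\tau_-+t)\le h(t)\le\tfrac12\log2\pi e(\tau_++t).$$

*(ii) If $u$ is one further row of $X_t$, then*
$$\mathrm{Ent}(u\mid X_t)\ge\frac p2\int\log(2\pi e\,\delta_t)\,dF_t-o(p).$$
*The same bound holds if the noise variance depends on $n$ and tends to $t$.*

*(iii) $p^{-1}\mathbb E\|\mathbb E(\Sigma\mid X)-\delta_0(X^\top X/n)\|_F^2\to0$.*

**Proof.** The density $p_t$ is a constant multiple of $q(X_t^\top X_t)$, where
$$q(A):=\mathbb E\exp\left\{-\tfrac12\mathrm{Tr}[(\Sigma+tI)^{-1}A]\right\}.$$
The function $\log q$ is convex and orthogonally invariant. Therefore $K(A):=-2\nabla\log q(A)$ is diagonal in any eigenbasis of $A$, and its eigenvalues $\kappa_i$ are a nonincreasing function of those of $A$. They lie in $(0,1/(\tau_-+t)]$. At $A=X_t^\top X_t$, we have $K=\mathbb E[(\Sigma+tI)^{-1}\mid X_t]$ and $\nabla\log p_t=-X_tK$.

(i) Let $\lambda_i$ be the eigenvalues of $S$. Taking conditional expectations in (2.2) gives $p^{-1}\sum_i\kappa_if(\lambda_i)\to\int f\psi_t\,dF_t$ in $L^1$ when $f(0)=0$. Pass to a subsequence along which this holds almost surely for a countable determining family of $f$.

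By Helly's theorem, the monotone functions $\lambda_i\mapsto\kappa_i$ have subsequential limits. Since $F_t$ has no atom in $(0,\infty)$, each limit equals $\psi_t$ there, $F_t$-almost everywhere. Hence $p^{-1}\sum_i\lambda_i[\kappa_i-\psi_t(\lambda_i)]^2\to0$ in probability. It also converges in mean, being dominated by a multiple of $p^{-1}\mathrm{Tr}\,S$.

So the Fisher information per entry tends to $J(t)$. It is at most $1/(\tau_-+t)$, by convexity of Fisher information. The entropy per entry obeys the two displayed Gaussian bounds, whose difference vanishes as $t\to\infty$. De Bruijn's identity and dominated convergence now give the limit $h$.

(ii) Given $X_t$, draw $\tilde u\sim N(0,\delta_t(S))$. Let $a_i$ and $\tilde a_i$ be the ordered eigenvalues of $S+uu^\top/n$ and $S+\tilde u\tilde u^\top/n$. By interlacing, $\xi(w):=\#\{i:\lambda_i\le w\}-\#\{i:a_i\le w\}$ takes values in $\{0,1\}$. For $\mathrm{Im}\,z>0$,
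$$\int\frac{\xi(w)}{w-z}\,dw=\log\left[1+n^{-1}u^\top(S-z)^{-1}u\right].$$
Define $\tilde\xi$ likewise. The quadratic form has conditional variance $O(1/n)$. By (2.2), it therefore has the same limit in probability for $u$ and for $\tilde u$.

The supports of $\xi$ and $\tilde\xi$ stay bounded with probability tending to one. So $\xi-\tilde\xi\to0$ weakly, and
$$\sup_w\Big|\sum_i(a_i-w)_+-\sum_i(\tilde a_i-w)_+\Big|=\sup_w\Big|\int_w^\infty(\xi-\tilde\xi)\Big|\to0$$
in probability. The sum of the $l$ largest $a_i$ equals $\min_w\{lw+\sum_i(a_i-w)_+\}$. Hence all partial sums of $a_i-\tilde a_i$ tend to zero uniformly.

By the mean value theorem, applied to the ordered eigenvalues,
$$\log q(nS+uu^\top)-\log q(nS+\tilde u\tilde u^\top)=-\frac n2\sum_i\kappa_i^\circ(a_i-\tilde a_i)$$
for a bounded monotone sequence $\kappa_i^\circ$. Summation by parts shows that this is $o(p)$ in probability. It is also $o(p)$ in mean, being bounded by $C(\|u\|^2+\|\tilde u\|^2)$.

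The conditional density $f$ of $u$ is proportional to $q(nS+uu^\top)$. By Gibbs' inequality,
$$\mathrm{Ent}(u\mid X_t)=-\mathbb E\log f(\tilde u)+o(p)\ge\mathrm{Ent}(\tilde u\mid X_t)+o(p),$$
which is the claim. The argument used only the limiting spectrum of $\Sigma+tI$, so the noise variance may vary with $n$.

(iii) Put $B:=\mathbb E(\Sigma\mid X)$ and $A:=\delta_0(X^\top X/n)$. Part (ii) and the maximum-entropy property of the Gaussian give $\mathbb E\log\det B\ge\mathbb E\log\det A-o(p)$. By (2.2), $\mathbb E\,\mathrm{Tr}(A^{-1}B)=p+o(p)$. Thus $\mathbb E\,D(A,B)=o(p)$. ∎

Write $\langle A,B\rangle:=\lim N^{-1}\mathbb E\,\mathrm{Tr}(A^\top B)$, and set $\Xi:=X_t\psi_t(S)$ and $W:=\sqrt tZ$. Part (i), integration by parts and Tweedie's formula $\mathbb E(W\mid X_t)=-t\nabla\log p_t$ give
$$\langle\Xi,\Xi\rangle=J(t),\qquad\langle\Xi,X_t\rangle=1,\qquad\langle\Xi,W\rangle=tJ(t).\tag{A.1}$$

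**Lemma A.2.** *The function $J$ is continuous and nonincreasing, and $(\tau_-+t)J(t)$ is nondecreasing. The function $V(t):=1/J(t)-t$ is nondecreasing, with values in $[\tau_-,\rho]$.*

**Proof.** Stam's inequality for Fisher information shows that $V$ is nondecreasing, so $J$ is nonincreasing. We already know that $J(t)\le1/(\tau_-+t)$. By (A.1) and Cauchy–Schwarz, $J(t)\ge1/(\rho+t)$. It remains to show that $(\tau_-+t)J(t)$ is nondecreasing; continuity then follows.

Let $m$ be the Stieltjes transform of the continuous part of $F_t$. On the support of that part, $\psi_t=|1-c|/\lambda-2c\,\mathrm{Re}\,m$. Closing the contour in the upper half-plane gives $\int_{\mathbb R}m^2=\int_{\mathbb R}\lambda m^3=0$. Taking imaginary parts,
$$\int F_t'\,\mathrm{Re}\,m=0,\qquad\int\lambda F_t'\,(\mathrm{Re}\,m)^2=\frac{\pi^2}3\int\lambda\,(F_t')^3.$$
Let $Q_t$ be the quantile function of $\sqrt\lambda$ under the continuous part of $F_t$. The two identities yield
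$$J(t)=\int_0^{\min\{1,1/c\}}\left[\frac{(1-c)^2}{Q_t(w)^2}+\frac{\pi^2c^2}{3\,Q_t'(w)^2}\right]dw.\tag{A.2}$$

Since $p_t$ solves the heat equation, the flow $\dot A=-\frac12\nabla\log p_t(A)=\frac12AK$ carries $p_t$ to $p_{t'}$ for $t'>t$. The vector field is smooth and has linear growth. The flow keeps the singular vectors fixed and preserves the order of the singular values $s_i$, which obey $\dot s_i=\frac12\kappa_is_i$. If $s_i\le s_l$, then $\kappa_i\ge\kappa_l$, and so
$$\dot s_i\le\frac{s_i}{2(\tau_-+t)},\qquad\dot s_l-\dot s_i\le\frac{s_l-s_i}{2(\tau_-+t)}.$$

Thus the singular values and their gaps grow by a factor of at most $\theta:=\sqrt{(\tau_-+t')/(\tau_-+t)}$. In the limit, $Q_{t'}\le\theta Q_t$ and $Q_{t'}'\le\theta Q_t'$ almost everywhere. By (A.2), $J(t')\ge J(t)/\theta^2$. ∎

### A.2 The Scalar Equation

In the scalar model, put $b(v):=-\mathbb E\log L_v(y\mid\mu)$. This is finite, because the divergence of $L_v(\cdot\mid\mu)\nu$ from $\nu$ is at most that of $N(\mu,v)$ from $N(0,1)$. Let $d(v):=v-v^2j(v)$ be the minimum mean squared error of $x$ given $(\mu,y)$.

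**Lemma A.3.** *The functions $vj(v)$ and $T(v):=1/j(v)-v$ are continuous and nondecreasing. Also $b'=j/2$ and $|\partial_\mu g_v|\le1/v$.*

**Proof.** Let $s:=1/v$ and $U:=\mathrm{Var}(x\mid\mu,y)$. By (A3) and the Brascamp–Lieb inequality, $0\le U\le v$. This bounds $\partial_\mu g_v=(U-v)/v^2$.

The forecast $\mu$ is equivalent to a Gaussian observation of $x$ with precision $s-1/\rho$. Hence $\partial_sd=-\mathbb E\,U^2$. Since $j=s-s^2d$, we get $\partial_sj=\mathbb E(1-sU)^2$. The variable $1-sU$ lies in $[0,1]$ and has mean $j/s$, so
$$(j/s)^2\le\partial_sj\le j/s.$$
These are the two monotonicity claims. Finally, the I-MMSE identity, applied with and without $y$, gives $\partial_sb=-(v-d)/2$. This says that $b'=j/2$. ∎

**Proof of Theorem 2.1.** The maps $T$ and $V$ are continuous and nondecreasing, $T$ is positive by (A4), and $v_1\le v_0$. So (2.4) decreases to a solution of (2.3). The solutions are exactly the pairs $(t,V(t))$ with
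$$tJ(t)+V(t)\,j(V(t))=1.\tag{A.3}$$
The first term is strictly increasing by Lemma A.2, and the second is nondecreasing by Lemmas A.2 and A.3. ∎

### A.3 Diagrams

For later use, we allow the rows to be divided into two *classes*, each containing a limiting positive fraction of them. Let $G$ be a standard Gaussian $n\times p$ matrix independent of $(\varepsilon_{ij})$, and put $\zeta_{ij}:=(G_{ij},\varepsilon_{ij})$. Distances between $n\times p$ matrices are measured in the norm $(N^{-1}\mathbb E\|\cdot\|_F^2)^{1/2}$.

A *diagram* $\Delta$ is a finite connected simple bipartite graph with the following data:

- Its two sides are the row vertices and the column vertices, and each row vertex is assigned a class.
- One row vertex and one column vertex are *terminals*. The other vertices are *interior*.
- Each edge $a$ carries a function $f_a$ such that $f_a(\zeta_{11})$ has mean zero and finite moments of all orders.

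Let $|\Delta|$ be the number of vertices. We identify $\Delta$ with the matrix
$$\Delta_{ij}:=n^{-(|\Delta|-2)/2}\sum_\iota\prod_af_a(\zeta_{\iota(a)}).$$
The sum runs over injective assignments $\iota$ of indices to vertices that respect sides and classes and send the terminals to $i$ and $j$. Row and column indices are regarded as distinct.

A *block* is a diagram without a cut vertex. A single edge is a block, so $G$ is a sum of blocks. A *chain* is obtained by joining an odd number $m\ge3$ of blocks in series, alternately at their column and row terminals. We need three elementary observations.

- In a chain, the terminals are not adjacent and the interior is connected.
- Joining two or more chains in parallel gives a block. So does joining a single edge in parallel with one or more chains.
- The entries of a block and of a chain are uncorrelated, since the two graphs are not isomorphic.

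**Lemma A.4.**

*(a) At a given entry $e$, any finitely many chains are independent of $\zeta_e$ and converge, with all moments, to a centered Gaussian vector. Their parallel composition differs from their Wick product by $o(1)$ in $L^2$.*

*(b) Let $W$ be a linear combination of blocks such that $\mathbb E\,W_e^2\to t$ and $\mathbb E\,W_eG_e\to0$ in each class. Consider a word in $G/\sqrt n$, $W/\sqrt n$, their transposes and the class projections. Its normalized trace has the same limit, in mean and in probability, as when $W$ is replaced by an independent matrix $\sqrt tZ$.*

*(c) For such $W$, odd $m$ and $B_l\in\{G,W\}$, the product $B:=n^{-(m-1)/2}B_1B_2^\top\cdots B_m$ is at distance $o(1)$ from a fixed linear combination of $G$, $W$ and chains.*

**Proof.** We expand expectations of products of diagrams and group the terms by their pattern of coinciding indices. A pattern contributes only if every pair of indices used as an edge is used by at least two of the diagrams.

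(a) Independence holds because a chain has no edge between its terminals. In a product of entries at $e$, each interior index must occur at least twice. By the normalization, only patterns in which it occurs exactly twice survive.

If two interior vertices share such an index, then their edges coincide, and so do the indices of their neighbors. Hence the connected components of the interiors are matched in pairs, always between different diagrams. This is Wick's rule, and for parallel compositions it is the rule for Wick products. Expanding the squared difference gives the last assertion.

(b) By linearity, it suffices to consider $n^{-m-1}\mathbb E\,\mathrm{Tr}(\Delta_1\Delta_2^\top\cdots\Delta_{2m}^\top)$ for blocks $\Delta_l$; the class projections only select blocks. A pattern with $I$ distinct indices contributes at most a constant times $n$ to the power
$$I-1-\tfrac12\sum_l(|\Delta_l|-1).$$

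Read block $l$ at time $l$, from its entry terminal to its exit terminal. Regard the starting index as also being used at times $0$ and $2m+1$. Call a vertex *new* if its index is not used earlier, and *final* if its index is not used later. Then $2(I-1)$ is the total number of new vertices plus the total number of final vertices.

No vertex is both new and final, and no edge joins a new vertex to a final one. Otherwise some edge would be used only once. The entry terminal is not new and the exit terminal is not final. By connectedness, each block therefore has a vertex that is neither new nor final. So the exponent is at most zero.

If the exponent is zero, each block has exactly one such vertex. Deleting it leaves the block connected, so there are two cases:

- All vertices but the entry are new. We say that the block *opens*.
- All vertices but the exit are final. We say that the block *closes*.

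The first block opens and the last one closes. Let $\Delta_l$ be the first block that closes. The images of $\Delta_1,\dots,\Delta_{l-1}$ are joined in series, with no other coincidences. Let $\mathcal I$ be the set of final indices of $\Delta_l$, and let $w$ be its exit index.

Every edge of $\Delta_l$ meets $\mathcal I$, so it must have been used earlier. The image of $\Delta_l$ has no cut vertex and contains the exit of $\Delta_{l-1}$. It therefore lies within the image of $\Delta_{l-1}$.

Conversely, every earlier edge meeting $\mathcal I$ must be used by $\Delta_l$. The image of $\Delta_{l-1}$ remains connected after deleting $w$, so $\mathcal I$ consists of all its indices except $w$. The entry index of $\Delta_{l-1}$ is not in $\mathcal I$, because it is either the starting index or meets an edge of $\Delta_{l-2}$. So it equals $w$.

Thus $\Delta_l$ retraces $\Delta_{l-1}$, and the indices in $\mathcal I$ occur nowhere else. Delete these two blocks and repeat. We conclude that the surviving patterns are the noncrossing pairings of the blocks, with paired blocks identified and no further coincidences.

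Each pair contributes the limiting covariance of the entries of its two blocks, times the limit of $1/n$ times the number of choices for the terminal it encloses. The limit therefore depends on the blocks only through these covariances and their terminal classes. It is the same for $W$ as for $\sqrt tZ$.

For a product of two traces, read them consecutively and regard both starting indices as used at the very beginning and at the very end. The same argument shows that surviving patterns have no index common to both traces. So the variance tends to zero.

(c) Suppose that a consecutive run of blocks in the trace is replaced by the chain they form. This imposes distinct indices within the run. It removes exactly those noncrossing pairings that have a pair inside the run.

Let $\omega$ range over the noncrossing partial pairings of $\{1,\dots,m\}$ in which no pair encloses an unpaired letter. Let $c_\omega$ be the product of the weights of its pairs, summed over classes. These weights do not depend on the classes of the adjacent letters, since the covariances of $G$ and $W$ do not. Let $B^\omega$ be the multilinear series composition of the unpaired letters. It is $G$, $W$ or a linear combination of chains. Put $B^\circ:=\sum_\omega c_\omega B^\omega$.

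A noncrossing pairing of the letters of $BB^\top$ splits uniquely into one such $\omega$ on each side and a nested matching of the remaining letters. Hence $\langle B,B\rangle=\langle B,B^\circ\rangle=\langle B^\circ,B^\circ\rangle$, and $B-B^\circ$ tends to zero. ∎

### A.4 Proof of Theorem 3.1

We prove a slightly stronger statement. A second class of rows may be present, observed in white noise of variance $t_*$. The functions $F_t$ and $J$, and the recursion (2.4), then refer to the total number of rows. On the second class, define $R_k$ as the observation plus independent $N(0,t_k-t_*)$ noise. All auxiliary noises are included in $\varepsilon$. We show that (i) and (iii) hold within each class.

Call a sequence of matrices *regular* if, for every $\epsilon>0$, it is eventually within $\epsilon$ of a fixed linear combination of $G$ and chains. By Lemma A.4(a), the entries of regular sequences with convergent covariances are asymptotically jointly Gaussian and independent of $\varepsilon_e$.

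*Step 0: $X$ is regular.* The law of $X$ is invariant under left and right rotations. Construct $G$ with the same uniformly distributed singular vectors as $X$, and with independent, ordered, Gaussian-ensemble singular values.

Both singular value distributions converge, and the limit for $G$ has no atoms. The monotone map between the two limits can be approximated in $L^2$ by odd polynomials. So $X$ is approximable by linear combinations of the products $n^{-l}G(G^\top G)^l$. Lemma A.4(c) shows that $X$ is regular.

The induction hypothesis is that $M_k$ is regular and that, in each class, both $\mathbb E\,M_{k,e}^2$ and $\mathbb E\,M_{k,e}X_e$ tend to $\rho-v_k$ on average over $e$. It holds for $k=0$, and it implies (i).

*Step 1: the entrywise step.* We first record an approximation fact. Let $\Gamma(\mu,x,\varepsilon)$ be measurable and continuous in $\mu$. Suppose that, for $a=1$ or $a=2$,
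$$|\Gamma|^a\le\Gamma_0(x,\varepsilon)+C\mu^2,$$
where $\Gamma_0$ is integrable when $x\sim N(0,\tau_+)$. Then $\Gamma$ can be approximated in $L^a$ by bounded Lipschitz functions, simultaneously in the scalar model and at $(M_{k,e},X_e,\varepsilon_e)$ for all large $n$.

Indeed, the law of $X_e$ is at most a constant multiple of $N(0,\tau_+)$, and $M_{k,e}^2$ is uniformly integrable. So we may truncate $\Gamma$ and $\mu$, and then apply Lusin's theorem to the map $(x,\varepsilon)\mapsto\Gamma(\cdot,x,\varepsilon)$.

This fact applies to $g_v$ with $a=2$ and to $\log L_v$ with $a=1$. Both have the required integrability in the scalar model with $\tau_+$ in place of $\rho$, and the bound $|\partial_\mu g_v|\le1/v$ lets us move $\mu$ to zero.

On the first class, the entries of $W_k:=R_k-X$ are given by
$$\Gamma=\frac{g_{v_k}(y,\mu)}{j(v_k)}-(x-\mu).$$
In the scalar model, $\mathbb E(g_v\mid\mu)=0$ and $\mathbb E[g_v\cdot(x-\mu)]=vj(v)$. So $\Gamma$ is centered, is uncorrelated with $\mu$ and $x$, and has variance $1/j(v_k)-v_k=t_k$. The same is trivially true on the second class.

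Replace $\Gamma$ by a bounded Lipschitz approximation. Then replace $M_k$ and $X$ by approximations $a_1G+C_1$ and $a_2G+C_2$, where $C_1$ and $C_2$ are linear combinations of chains. Within each class, expand the resulting function in Wick polynomials $\mathcal W_\beta$ of the limiting Gaussian variables $C_1,C_2$, and truncate. By Lemma A.4(a), we obtain an arbitrarily accurate approximation of $W_k$ of the form
$$\sum_\beta f_\beta(\zeta_e)\,\mathcal W_\beta(C_{1,e},C_{2,e}),$$
with finitely many bounded functions $f_\beta$.

Realize $(\mu,x)$ and the limits of $(G_e,C_{1,e},C_{2,e})$ as a jointly Gaussian vector, independent of $\varepsilon$, by passing to a subsequence. The variable $\Gamma$ is orthogonal to the constants and to every linear function of this vector, because the part of such a function orthogonal to $(\mu,x)$ is independent of $(\mu,x,\varepsilon)$. So the projection of our approximation onto the span of $1,G_e,C_{1,e},C_{2,e}$ is small. Remove it.

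Now split each $f_\beta$ into its mean and a centered part. Every remaining term is of one of three kinds:

- a centered function of $\zeta_e$;
- such a function times a Wick product of one or more chains;
- a Wick product of two or more chains.

By Lemma A.4(a), each of these is asymptotically a linear combination of blocks. After a small rescaling within each class, we have shown that $W_k$ is approximable by matrices $W$ that satisfy the hypothesis of Lemma A.4(b) with $t=t_k$.

*Step 2: the spectral step.* Applying a Lipschitz function to singular values, as an odd or as an even function, is a Lipschitz operation in Frobenius norm. This follows by passing to the symmetric dilation. The ordered singular values are also Lipschitz in the matrix.

Approximate $R_k$ by an odd polynomial in $G$ plus $W$. By Lemma A.4(b), its singular value distribution converges in quadratic Wasserstein distance to that of $X_{t_k}$. This gives the first part of (ii).

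We may therefore approximate bounded continuous functions of $S_k$, first by Lipschitz functions and then by polynomials. Lemma A.4(b) shows that all classwise inner products among $X$, $W_k$ and $R_k\psi_{t_k}(S_k)$ have their white-noise limits. In the white-noise model the rows are exchangeable, so these limits do not depend on the class. Formula (A.1) now gives (iii). It also gives, in each class,
$$\langle M_{k+1},W_k\rangle=0,\qquad\langle M_{k+1},X-M_{k+1}\rangle=0,\qquad\langle X-M_{k+1},X-M_{k+1}\rangle=v_{k+1}.$$

By Lemma A.4(c), $M_{k+1}$ is approximable by $aG+a'W$ plus chains. The matrix $W$ is asymptotically orthogonal to $G$ and to chains, and $t_k>0$. So the first identity forces $a'$ to be small. Thus $M_{k+1}$ is regular. The other two identities complete the induction.

Finally, $S_k$ depends on $\Sigma$ only through $X$. By Lemma A.1(iii),
$$\mathbb E\,\mathrm{Tr}[\Sigma f(S_k)]=\mathbb E\,\mathrm{Tr}[\delta_0(X^\top X/n)f(S_k)]+o(p).$$
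The same identity holds in the white-noise model. After division by $p$, the two right-hand sides have the same limit by Lemma A.4(b). So (2.2) gives the second part of (ii). ∎

### A.5 Proof of Theorem 3.2

Define
$$\Psi(t,v):=h(t)+b(v)-\tfrac12\log2\pi e(t+v).$$
Equation (2.3) says that both partial derivatives of $\Psi$ vanish. Along the monotone curve $t=T(v)$, we have $\partial_v\Psi=0$ and
$$\partial_t\Psi=\frac{tJ(t)+vj(v)-1}{2t}.$$
The numerator is nondecreasing along the curve and vanishes at $(t_*,v_*)$. Hence
$$\Psi(t_*,v_*)\le\Psi(T(v),v)\qquad\text{for all }v\in(0,\rho].\tag{A.4}$$

Below we vary the observation mechanism along a path. By (A.3), the solution of (2.3) will move continuously and monotonically. The chain rule for continuous functions of bounded variation then shows that only the explicit dependence of $\Psi$ on the path parameter contributes to its increment.

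*Step 1: an upper bound on the entropy of $Y$.* For $0<u<1$, let $Y^u$ reveal each entry of $Y$ independently with probability $u$. This mechanism satisfies (A3) and (A4), with information $uj(v)$. Let $(t^u,v^u)$ be its solution of (2.3).

The chain rule for entropy, applied in a uniformly random order, gives
$$\mathrm{Ent}(Y)=\int_0^1\sum_e\mathrm{Ent}(Y_e\mid Y^u,\ e\text{ hidden})\,du.$$
Run (3.1) on $Y^u$. By Gibbs' inequality, each summand is at most
$$-\mathbb E[\log L_{v_k}(Y_e\mid M_{k,e})\mid e\text{ hidden}].$$
By Theorem 3.1(i) and the approximation fact in Step 1 of Section A.4, the average of this over $e$ tends to $b(v_k)$. Let $k\to\infty$. The summands are nonpositive, so Fatou's lemma gives
$$\limsup N^{-1}\mathrm{Ent}(Y)\le\int_0^1b(v^u)\,du.$$

The function $h(t^u)+ub(v^u)-\frac12\log2\pi e(t^u+v^u)$ has derivative $b(v^u)$. It vanishes as $u\to0$, because $t^u\to\infty$ and $h$ obeys the bounds of Lemma A.1(i). Therefore
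$$\mathrm{Ent}(Y)\le N\Psi(t_*,v_*)+o(N).\tag{A.5}$$

*Step 2: a lower bound, with extra rows.* Fix $\beta\ge0$ with $c/(1+\beta)\ne1$. Add $n':=\lfloor\beta n\rfloor$ further rows $X'$ from $N(0,\Sigma)$, and put $N':=n'p$. Bars denote quantities for the concentration $c/(1+\beta)$. In particular, $(\bar t,\bar v)$ solves the barred version of (2.3). Let $R':=X'+\sqrt{\bar t}\,Z'$. We claim that
$$\mathrm{Ent}(Y,R')\ge N\bar\Psi(\bar t,\bar v)+N'\bar h(\bar t)-o(N).\tag{A.6}$$

For $s\ge0$, consider the mechanism $(y,\sqrt s\,x+z)$ with independent $z\sim N(0,1)$. It satisfies (A3) and (A4). Its scalar error is $d(w)$, where $w:=v/(1+sv)$, so its information is $j^s(v)=(v-d(w))/v^2$. The function
$$b^s(v):=b(w)+\tfrac12\log(1+sv)$$
satisfies $\partial_vb^s=j^s/2$ and $\partial_sb^s=d(w)/2$.

Let $(t^s,v^s)$ solve the barred equation (2.3) for this mechanism. Then $t^s$ is continuous and nonincreasing in $s$, and $t^s\le1/s$. At this solution,
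$$d(w)=t^s-(t^s)^2\bar J(t^s)=:d^s.$$
Let $\bar\Psi^s$ be $\bar\Psi$ with $b^s$ in place of $b$. We compare
$$\mathcal E_n(s):=\mathrm{Ent}\left(Y,\ \sqrt s\,X+Z,\ X'+\sqrt{t^s}\,Z'\right)-\frac N2\log2\pi e$$
with
$$\mathcal E(s):=N\bar\Psi^s(t^s,v^s)+N'\bar h(t^s).$$
At $s=0$, these are the two sides of (A.6), apart from the error term.

Let $d_{1,n}(s)$ and $d_{2,n}(s)$ be the minimum mean squared errors per entry of $X$ and $X'$, given the data appearing in $\mathcal E_n(s)$. The I-MMSE identity gives
$$\mathrm d\mathcal E_n=\frac N2\,d_{1,n}(s)\,\mathrm ds+\frac{N'}2\,[d_{2,n}(s)-t^s]\,\mathrm d(1/t^s).$$
The function $\mathcal E$ satisfies the same identity with $d^s$ in place of both errors. By the two-class version of Theorem 3.1(iii), with $k\to\infty$, both errors have upper limit at most $d^s$. They are also bounded by $\tau_+$. Hence, for each fixed $s$,
$$\mathcal E_n(s)-\mathcal E_n(0)\le\mathcal E(s)-\mathcal E(0)+o(N).\tag{A.7}$$

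We now bound $\mathcal E_n(s)$ from below. Adding independent noise increases entropy. So the two Gaussian observations have joint entropy at least
$$(N+N')\bar h(0)+\frac N2\log s-o(N).$$

For the conditional entropy of $Y$, write $X=X^\circ+\sqrt{\tau_-}\,Z^\circ$, where the rows of $X^\circ$ have covariance matrix $\Sigma-\tau_-I$. Condition also on $X^\circ$, which can only lower the entropy. The entries of $X$ then become independent Gaussians of variance $w_0:=\tau_-/(1+s\tau_-)$. Given $\Sigma$, their conditional means in column $l$ have law $N(0,\Sigma_{ll}-w_0)$, and $\Sigma_{ll}\to\rho$ in probability. By dominated convergence, the conditional entropy of $Y$ is at least $Nb(w_0)-o(N)$. Thus
$$\mathcal E_n(s)\ge(N+N')\bar h(0)+N\left[b(w_0)+\tfrac12\log\frac s{2\pi e}\right]-o(N).$$

On the other hand, with $w=v^s/(1+sv^s)$,
$$\mathcal E(s)=(N+N')\bar h(t^s)+N\left[b(w)+\tfrac12\log\frac{1+sv^s}{2\pi e(t^s+v^s)}\right].$$
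As $s\to\infty$, we have $t^s\to0$ while $v^s\in[\tau_-,\rho]$. Since $vj(v)\le1$, we also have $|b(w)-b(w_0)|\le\frac12|\log(w/w_0)|\to0$. Consequently,
$$\limsup_{s\to\infty}\limsup_{n\to\infty}N^{-1}[\mathcal E(s)-\mathcal E_n(s)]\le0.\tag{A.8}$$
Together, (A.7) and (A.8) prove (A.6).

*Step 3: estimation of $X$.* Take $\beta=0$. By (A.5) and (A.8),
$$\limsup_{s_1\to\infty}\limsup_{n\to\infty}\int_0^{s_1}[d^s-d_{1,n}(s)]\,\mathrm ds\le0.$$
The integrand is bounded and has nonnegative lower limit. So the integral over every fixed interval $[0,s_0]$ tends to zero.

The error $d_{1,n}$ is nonincreasing and $d^s$ is continuous. Letting $s_0\to0$ gives
$$\liminf_nd_{1,n}(0)\ge d^0=\frac{t_*v_*}{t_*+v_*}.$$
The estimator $\widehat X_k$ attains this value as $k\to\infty$, by Theorem 3.1(iii). This proves (3.3). The Pythagorean identity for conditional expectations gives the part of (3.4) concerning $X$.

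*Step 4: estimation of $\Sigma$.* Take $\beta>0$. Since $\bar t=T(\bar v)$, we may apply (A.4) at $(\bar t,\bar v)$. Subtracting (A.5) from (A.6) then gives
$$\mathrm{Ent}(R'\mid Y)\ge(N+N')\bar h(\bar t)-Nh(\bar t)-o(N)=\mathrm{Ent}(R'\mid X_{\bar t})-o(N).\tag{A.9}$$
In words, $Y$ predicts new rows no better than the white-noise sample does.

Each additional row contributes entropy $O(p)$, so $\bar h\to h$ as $\beta\to0$. These functions are concave and differentiable. Hence $\bar J\to J$ on $(0,\infty)$, and $\bar t\to t_*$ by (A.3). We may therefore let $\beta=\beta_n\to0$ so slowly that the error in (A.9) is $o(N')$ and $n'\to\infty$.

Put $\Sigma^B:=\mathbb E(\Sigma\mid Y)$. By maximum entropy,
$$\mathrm{Ent}(R'\mid Y)\le\frac{n'}2\,\mathbb E\log\det\left[2\pi e(\Sigma^B+\bar tI)\right].$$
By exchangeability, $\mathrm{Ent}(R'\mid X_{\bar t})$ is at least $n'$ times the entropy of one further row given $n+n'$ white-noise rows. Since $p/(n+n')\to c$, Lemma A.1(ii) applies to this entropy. We obtain
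$$\mathbb E\log\det(\Sigma^B+t_*I)\ge p\int\log\delta_{t_*}\,dF_{t_*}-o(p).\tag{A.10}$$

For a continuous function $f$ with values in a compact subset of $(0,\infty)$, define
$$\mathcal L(f,t):=\int\left(\log f+\frac{\delta_t}f-1\right)dF_t.$$
Theorem 3.1(ii), inequality (A.10) and $t_k\ge t_*$ give
$$\limsup_n\frac1p\mathbb E\,D\left(f(S_k),\Sigma^B+t_kI\right)\le\mathcal L(f,t_k)-\mathcal L(\delta_{t_*},t_*).$$

The measures $dF_t$ and $\delta_t\,dF_t$ are weakly continuous in $t$. This follows from (2.2), because $X_t$ is mean-square continuous in $t$, uniformly in $n$. Also, $f=\delta_t$ minimizes $\mathcal L(f,t)$. So the right-hand side tends to zero as $k\to\infty$, both for $f=\delta_{t_*}$ and for $f=\delta_{t_k}$.

The choice $f=\delta_{t_k}$ completes the proof of (3.4). For the choice $f=\delta_{t_*}$, Theorem 3.1(ii) shows that $\delta_{t_*}(S_k)-t_kI$ has limiting risk
$$\int(\tau+t_k)^2dH+\int\left(\delta_{t_*}^2-2\delta_{t_*}\delta_{t_k}\right)dF_{t_k}.$$
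This estimator approximates $\Sigma^B$, and its risk converges to the right-hand side of (3.2). ∎

### A.6 Proof of Theorem 3.3

The Marčenko–Pastur map from population spectra to limiting sample spectra is weakly continuous and injective on the laws supported by a compact subset of $(0,\infty)$; see Ledoit and Wolf (2015, proof of Theorem 2.2).

The QuEST values are uniformly bounded. The spectrum of $S_0$ converges to $F_{t_0}$ in first Wasserstein distance, by Theorem 3.1(ii). Subtract $p^{-1}\sum_i\lambda_i(S_0)^2$ from the objective function, and compare its values at $\widehat{\boldsymbol\tau}$ and at the true eigenvalues. This shows that every subsequential limit of the estimated spectrum generates $F_{t_0}$. So that limit is $H$, and bounded supports give the first claim.

Next, fix $\lambda>0$ with $F_t'(\lambda)>0$. The number $(c-1)/\lambda+c\,\breve m_t(\lambda)$ is a root $m$, in the open upper half-plane, of
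$$z=-\frac1m+c\int\frac{\tau+t}{1+(\tau+t)m}\,dH(\tau)$$
at $z=\lambda$. For $\mathrm{Im}\,z>0$, this equation has only one such root, and that root is the transform in question (Silverstein, 1995). By Hurwitz's theorem, the boundary value is jointly continuous in $(\lambda,t,c,H)$ at the given point. When $c>1$, the value $\delta_t(0)$ is determined by the unique positive root at $z=0$, which is also continuous in $(t,c,H)$.

Hence the estimated versions of $\psi_t$ and $\delta_t$ converge locally uniformly on an open set carrying the continuous part of $F_t$. The estimated $\delta_t$ also converges at the atom. Both are bounded by construction. The estimated $J$ converges as well.

The function $g_v$ is Lipschitz in $\mu$, and $|\partial_vg_v|\le C(1+|g_v|)$ for $v\in[\tau_-,\rho]$. The latter bound follows by differentiating the posterior mean. It uses the fact that the third central moment of a log-concave law is at most a constant times its variance to the power $3/2$.

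Induction on $k$ now shows that the estimated $t_k$ and $v_k$ converge in probability to their oracle values. It also shows that the estimated and oracle iterates differ by $o(\sqrt N)$ in Frobenius norm, in probability. The final covariance estimators are bounded in operator norm, so they converge to each other in mean square. ∎

### A.7 Proof of Theorem 4.1

For $s>0$, let $h_0(s)$ and $J_0(s)$ be the limiting entropy and Fisher information per entry of $L+\sqrt s\,Z$. Apply Lemma A.2 to $\Sigma_0+\epsilon I$ and let $\epsilon\to0$. This shows that $sJ_0(s)$ is nondecreasing.

The projections of rank $r$ in $\mathbb R^p$ have a $\sqrt s$-net in operator norm with at most $(C/\sqrt s)^{r(p-r)}$ elements, for $s\le1$ (Szarek, 1982). Condition on the net element nearest to the projection onto the range of $\Sigma_0$. Each row of $L+\sqrt s\,Z$ then has variance at most $C$ in $r$ orthogonal directions, and at most $Cs$ in the remaining $p-r$ directions. Therefore
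$$\mathrm{Ent}(L+\sqrt s\,Z)\le CN+\tfrac12(n-r)(p-r)\log s,$$
and so $h_0(s)\le C+\frac12(1-\alpha_*)\log s$.

Suppose that $sJ_0(s)<1-\alpha_*$ for some $s$. By monotonicity, the same holds with a fixed margin for all smaller $s$. Since $h_0'=J_0/2$, this contradicts the last bound as $s\to0$. Hence $sJ_0(s)\ge1-\alpha_*$ for all $s>0$.

For $X=L+\sigma Z$, we have $J(t)=J_0(t+\sigma^2)$. By (2.5),
$$1-\alpha\ge(1-\alpha_*)\,\frac{t_*}{t_*+\sigma^2},\qquad\text{so}\qquad t_*+\sigma^2\le\sigma^2\,\frac{1-\alpha_*}{\alpha-\alpha_*}.$$
Finally, Theorem 3.1(iii) gives $\limsup_nN^{-1}\mathbb E\|R_k-L\|_F^2\le2(t_k+\sigma^2)$. Let $k\to\infty$. ∎
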